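\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,times,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Multicommodity Rent-or-Buy in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time approximation scheme (PTAS) for the
multicommodity rent-or-buy problem in planar graphs, with arbitrary edge
lengths, demands and ratio of buying to renting cost. The best published
ratio that we know of, even for planar graphs, is $5$ \cite{FKLS}. Our result
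generalizes the PTAS of Bateni, Hajiaghayi and Marx \cite{BHM} for planar
Steiner forest. We first use primal-dual clustering with inflated potentials
to reduce the problem, in any graph, to instances that can be served from one
cheap connected subgraph. The main technical step shows that, after a cheap
contraction, a planar graph with such a subgraph embeds with expected stretch
close to $1$ into a nested family of two-terminal networks. There the problem
yields to dynamic programming.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Rent-or-buy is a basic model of network design with economies of scale. The
input to the \emph{multicommodity rent-or-buy} problem is an undirected graph
$G=(V,E)$ with nonnegative edge lengths $c$, pairs $s_1t_1,\dots,s_kt_k$ with
positive demands, and a number $M>0$. Every demand must be routed between the
two vertices of its pair. An edge $e$ can be rented for $c(e)$ per unit of
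flow, or bought for $Mc(e)$ and then used without limit. Let the
\emph{weight} $w_i$ be the $i$th demand divided by $M$. After dividing all
costs by $M$, the goal is to choose a set $F\subseteq E$ of bought edges that
minimizes
\[
  \cost(F)=\len(F)+\sum_i w_i\,d_F(s_i,t_i).
\]
Here $\len(F)$ is the total length of $F$, and $d_F$ is the shortest-path
distance when the edges of $F$ have length zero. We write $d$ for
$d_\emptyset$ and $\opt$ for the minimum cost. When all weights are at least
$1$, this is the Steiner forest problem.

Kumar, Gupta and Roughgarden \cite{KGR} gave the first constant-factor
approximation. The constant was reduced by means of random sampling and cost
sharing \cite{GKPR,BKLP}, and Fleischer, K\"onemann, Leonardi and Sch\"afer
\cite{FKLS} brought it to $5$. In planar graphs there is a PTAS for Steiner
tree \cite{BKM} and for Steiner forest \cite{BHM}. For multicommodity
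rent-or-buy, however, we know of no published algorithm that does better in
planar graphs than in general ones.

In this paper we show that the planar problem has a PTAS. A \emph{skeleton}
is a connected subgraph $T$ with at least one edge. For a set $I$ of pairs let
\[
  W(I,T)=\len(T)+\sum_{i\in I}w_i\bigl(d(s_i,T)+d(t_i,T)\bigr).
\]
This is the cost of buying $T$ and renting a path from every terminal to it,
so it is an upper bound on the optimum $\opt(I)$ for the pairs in $I$. We
state our two theorems for connected graphs with unit edge lengths;
Appendix~\ref{app:unit} reduces the general problem to this case. The first
theorem does not need planarity.

\begin{theorem}\label{thm:reduction}
For each fixed $\eps\in(0,1/2]$, a randomized polynomial-time algorithm
partitions the pairs into sets $I_0,I_1,\dots,I_p$ and finds skeletons
$T_1,\dots,T_p$ such that
\[
  \E\Bigl[\sum_{i\in I_0}w_i\,d(s_i,t_i)+\sum_{j\ge1}\opt(I_j)\Bigr]
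  \le(1+O(\eps))\,\opt,
  \qquad
  \E\sum_{j\ge1}W(I_j,T_j)=O(\opt/\eps^{6}).
\]
\end{theorem}

The second solves a planar instance up to a small fraction of $W$.

\begin{theorem}\label{thm:skeleton}
Let $I$ be a set of pairs and $T$ a skeleton in an $n$-vertex planar graph,
and let $\delta\in(0,1)$. A randomized algorithm finds a solution of expected
cost at most $\opt(I)+\delta\,W(I,T)$ in time $n^{2^{O(1/\delta^2)}}$.
\end{theorem}

Apply Theorem~\ref{thm:skeleton} with $\delta=\eps^7$ to each $(I_j,T_j)$,
buy the union of the solutions, and rent shortest paths for $I_0$. Rescaling
$\eps$ gives our main result.

\begin{corollary}\label{cor:ptas}
For each fixed $\eps>0$, there is a randomized polynomial-time algorithm for
multicommodity rent-or-buy in planar graphs whose expected cost is at most
$(1+\eps)\opt$. The edge lengths, the demands and $M$ are part of the input.
\end{corollary}

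\begin{remark}
No solution costs less than $\opt$, so by Markov's inequality the best of $m$
runs costs at most $(1+2\eps)\opt$ with probability at least $1-2^{-m}$. The
problem contains planar Steiner tree and is therefore strongly NP-hard
\cite{GJ}. We leave open whether the exponent of the running time can be made
independent of $\eps$.
\end{remark}

\subsection{Overview of Techniques}

A \emph{route} for a pair is a walk between its terminals, and its
\emph{rent} is its length outside the bought edges. Constants in $O(\cdot)$
are absolute.

The schemes of \cite{BKM,BHM} start from a cheap subgraph that contains every
terminal. When the weights are small, no such subgraph need exist. Pairs of
small weight cannot be ignored either, since together they may account for
most of the cost. Prize-collecting Steiner forest presents a similar
difficulty, and it is APX-hard in series-parallel graphs \cite{BHM-pc}. What
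helps in rent-or-buy is that rent adds up along a route. If we can predict a
vertex on the route of a pair, we can replace the pair by two independent
ones. Our algorithm builds a graph in which such predictions are possible. It
has four steps.

\begin{enumerate}
\item Split the instance into parts, each with a cheap skeleton.
\item Extend a skeleton to a subset spanner and cut the spanner into nested
  \emph{cells} at widely separated random scales. Buy and contract a small
  part of the spanner, so that each cell is attached to the rest of it in at
  most two vertices, its \emph{poles}.
\item Give each cell a private copy of the nearby part of $G$, attached by
  long paths called \emph{tolls}. The graph $G$ embeds into the resulting
  network with expected stretch close to $1$.
\item Cut every pair at predicted poles, and optimize by a dynamic program
  whose state is a single number: the rent between the poles of a cell.
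\end{enumerate}

\noindent{\bf Finding skeletons:}
Step 1 uses the prize-collecting clustering of \cite{BHM}, a variant of the
algorithm of Goemans and Williamson \cite{GW}. Its first application decides
which pairs may ignore the bought edges. The technique of inflating penalties
in a primal-dual algorithm, so that what is left out matters little to an
optimal solution, is due to Chekuri, Ene and Korula \cite{CEK}; see also
\cite{BHM-pc}. We apply it to pairs sampled as in \cite{GKPR}. The second
application separates the remaining pairs, along the lines of \cite{BHM}.

\medskip
\noindent{\bf Controlling the error:}
There can be logarithmically many scales, so we cannot afford to lose a fixed
fraction of the cost at each one. We charge the losses to the faces of the
spanner and to the branches of a shortest-path tree. The charges to any one of
these decrease geometrically away from the scale of its own length. The tolls
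pay for the predictions. A route that leaves a cell in the unexpected
direction must later use a toll or reach a place where the spanner branches.

\medskip
\noindent{\bf Other related work:}
Buying and contracting a small part of a spanner is the basis of Klein's
framework \cite{Klein08}. Rent-or-buy is a special case of uniform
buy-at-bulk, for which tree embeddings give polylogarithmic ratios \cite{AA};
see \cite{CJ} for planar digraphs. Its single-sink case has better constants
in general graphs \cite{EGRS}. Following \cite{CLPP}, Le \cite{Le} recently
embedded planar graphs into graphs of treewidth $O(\log n/\eps)$ with expected
stretch $1+\eps$. This yields a PTAS for a wide range of problems that can be
solved in time singly exponential in the treewidth. We know of no such
algorithm for rent-or-buy, even with a loss of $1+\eps$, and Steiner forest is
already NP-hard at treewidth $3$ \cite{BHM}. Our embedding does not use these
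results.

\medskip
\noindent{\bf Outline:}
Section~\ref{sec:skeletons} proves Theorem~\ref{thm:reduction}.
Section~\ref{sec:cells} carries out steps 2 and 3. Section~\ref{sec:dp}
carries out step 4 and completes the proof of Theorem~\ref{thm:skeleton}.

\section{A Primal-Dual Reduction to Instances with a Skeleton}
\label{sec:skeletons}

By the components of an edge set $A$ we mean those of $(V,A)$, including
single vertices.

\begin{lemma}[Prize-collecting clustering {\cite[Section 3]{BHM}}]
\label{lem:pc}
Given $A\subseteq E$ and a potential $\phi(K)\ge0$ for each component $K$ of
$A$, one can find in polynomial time a set $A^+\supseteq A$ such that:
\begin{enumerate}
\item[(a)] $\len(A^+\setminus A)\le2\sum_K\phi(K)$;
\item[(b)] for every connected subgraph $R$ of $G$ there is a component $K^+$
  of $A^+$ such that the components of $A$ that meet $R$ and lie outside $K^+$
  have total potential at most $\len(R\setminus A)$.
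\end{enumerate}
\end{lemma}

The algorithm of \cite{BHM} is run on $G/A$, and (b) combines two of its
properties. The vertices that $R$ \emph{exhausts} have total potential at most
the length of $R$. Also, of any two vertices of $R$ in different components of
the output, $R$ exhausts at least one. Hence the unexhausted vertices of $R$
lie in a single component.

In this section $F$ is a fixed optimal solution, $Q_i$ is a simple
$s_i$--$t_i$ path of rent $r_i=d_F(s_i,t_i)$, and $\lambda_i=d(s_i,t_i)$. We
may assume that $\lambda_i\ge1$.

\subsection{Scaling Potentials to Anchor the Pairs}

Compute a solution $A$ with $\E\cost(A)\le5\,\opt$ \cite{FKLS}, and put
$\rho_i=d_A(s_i,t_i)$. Call pair $i$ \emph{short} if $\lambda_i\le4\rho_i$.
The sum of $w_i\lambda_i$ over the short pairs is at most $4\cost(A)$. Sample
each short pair independently with probability $p_i=\min\{1,w_i/\eps\}$. For a
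subgraph $K$ define
\[
  \size(K)=\len(K)+\sum_{j\text{ sampled},\ s_j\in K}\lambda_j .
\]
Apply Lemma~\ref{lem:pc} to $A$ with $\phi(K)=(24/\eps)\size(K)$, and call the
components of $A^+$ \emph{groups}. The components of $A$ have expected total
size $O(\opt/\eps)$, so the groups have expected total size $O(\opt/\eps^2)$.
A group $K$ \emph{anchors} pair $i$ if
\[
  \size(K)\ge\eps\lambda_i/4
  \qquad\text{and}\qquad
  d(s_i,K)+d(t_i,K)\le36\rho_i .
\]
Let $I_0$ be the set of pairs that no group anchors.

\begin{lemma}\label{lem:anchor}
$\E\sum_{i\in I_0}w_i(\lambda_i-r_i)=O(\eps)\,\opt$.
\end{lemma}

\begin{proof}
We first show that every pair in $I_0$ is short. Suppose that
$\lambda_i>4\rho_i$, and let $R$ be a simple $s_i$--$t_i$ path with $\rho_i$
edges outside $A$. By Lemma~\ref{lem:pc}(b), some group $K$ contains all but
at most $2\rho_i$ edges of $R$. Then $\len(K)\ge\lambda_i/2$ and
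$d(s_i,K)+d(t_i,K)\le2\rho_i$, so $K$ anchors $i$.

Number the short pairs in nondecreasing order of $\lambda_i$. Let $Q_i'$
consist of the first $2\lambda_i$ edges of $Q_i$, or of all of $Q_i$ if it has
fewer. Since $Q_i'$ has at least $\lambda_i$ edges and rent at most $r_i$,
\begin{equation}\label{eq:saving}
  \lambda_i-r_i\le|F\cap Q_i'| .
\end{equation}
An edge $e\in F\cap Q_i'$ is \emph{covered for $i$} if $e\in Q_j'$ for some
sampled $j\le i$. Fix $A$ and $e\in F$, and let the indices below range over
the short pairs with $e\in Q_i'$. The expected weight of those for which $e$
is not covered is
\begin{equation}\label{eq:uncovered}
  \sum_i w_i\prod_{j\le i}(1-p_j)\le\eps\sum_i p_i\prod_{j<i}(1-p_j)\le\eps .
\end{equation}

Suppose that at least $\eps\lambda_i$ edges are covered for $i$. Then the
sampled $j\le i$ for which $Q_j'$ meets $Q_i'$ satisfy
$\sum\lambda_j\ge\eps\lambda_i/2$. Take a minimal set of them with this
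property; it has $\sum\lambda_j\le2\lambda_i$. Let $R$ be the union of $Q_i'$
and their paths $Q_j'$. It is connected and has length at most $6\lambda_i$.
By Lemma~\ref{lem:pc}(b) there is a group $K$ such that the components of $A$
that meet $R$ outside $K$ have total size at most $\eps\lambda_i/4$. So the
chosen $j$ with $s_j\in K$ have $\sum\lambda_j\ge\eps\lambda_i/4$. Each of
these $s_j$ is within distance $4\lambda_i$ of $s_i$, and therefore
$d(s_i,K)+d(t_i,K)\le9\lambda_i\le36\rho_i$. Thus $K$ anchors $i$.

Hence fewer than $\eps\lambda_i$ edges are covered for any $i\in I_0$. By
\eqref{eq:saving} and \eqref{eq:uncovered}, the expectation in the lemma is at
most $4\eps\,\E\cost(A)+\eps\len(F)$.
\end{proof}

\subsection{Completing the Reduction}

For each $i\notin I_0$ choose a group $K_i$ that anchors it. For a group $K$
put
\[
  \omega(K)=\len(K)+\sum_{i:\,K_i=K}w_i\bigl(d(s_i,K)+d(t_i,K)\bigr).
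\]
Then $\E\sum_K\omega(K)=O(\opt/\eps^2)$. Apply Lemma~\ref{lem:pc} to $A^+$
with potentials $\omega(K)/\eps^4$. Let $T_1,\dots,T_p$ be the components of
the result that contain some $K_i$, and let $I_j=\{i:K_i\subseteq T_j\}$.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We have $\sum_jW(I_j,T_j)\le(1+2/\eps^4)\sum_K\omega(K)$, which gives the
second bound. A $T_j$ that is a single vertex is given one incident edge at
the end. This adds at most the total size of the groups, because an anchoring
group has size at least $1$.

For the first bound, apply Lemma~\ref{lem:pc} to $F$ with potentials
$\len(K)/\eps$. This is done only in the analysis. We get $F^+$ with
$\len(F^+)\le3\len(F)/\eps$. By part (b), each pair $i$ has a component
$\Phi_i$ of $F^+$ such that $Q_i$ has at most $(1+\eps)r_i$ edges outside
$F\cap\Phi_i$. If $Q_i$ has at most $\eps\lambda_i$ edges in $F\cap\Phi_i$,
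then $\lambda_i\le(1+O(\eps))r_i$, and we let the pair rent a shortest path.

For every other $i\notin I_0$, join $\Phi_i$ to $K_i$ in an auxiliary
bipartite graph. We have $\len(\Phi_i)>\eps\lambda_i$ and
$d(s_i,\Phi_i)\le2\lambda_i$. Therefore
\[
  d(\Phi_i,K_i)\le38\lambda_i=O(1/\eps)\cdot\min\{\len(\Phi_i),\size(K_i)\}.
\]
Take a rooted spanning forest of the auxiliary graph, realize each of its
edges by a shortest path in $G$, and charge that path to the child endpoint.
Each tree of the forest gives a connected subgraph $R$, consisting of its
groups, its components of $F^+$ and these paths. Summed over all trees,
$\len(R\setminus A^+)$ has expectation $O(\opt/\eps^3)$.

Apply Lemma~\ref{lem:pc}(b), for the clustering that produced the $T_j$, to
each $R$, and call the component it supplies $T_R$. A group in the tree of $R$
is \emph{exceptional} if it lies outside $T_R$. The sum of $\omega(K)$ over
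the exceptional groups has expectation
$\eps^4\cdot O(\opt/\eps^3)=O(\eps)\opt$.

We now build solutions for the sets $I_j$. Buy each exceptional group $K$ in
its own instance, and let all pairs with $K_i=K$ rent paths to it. This costs
$\omega(K)$. For each component $\Phi$ in the tree of $R$, buy $F\cap\Phi$ in
the instance of $T_R$, if there is one. This costs at most $\len(F)$ in total.
Every pair not yet served has $F\cap\Phi_i$ bought in its instance, and so
pays rent at most $(1+\eps)r_i$. Together with Lemma~\ref{lem:anchor}, this
proves the first bound.
\end{proof}

\section{The Reduction to Nested Networks: Building Cells}
\label{sec:cells}

From now on $G$ is planar, $T$ is a skeleton, $W=W(I,T)$ and
$\opt=\opt(I)\le W$. It suffices to achieve expected cost $\opt+O(\delta)W$
when $1/\delta$ is an integer larger than a suitable absolute constant. Put
\[
  \kappa=1/\delta^2,\qquad \beta=2^\kappa .
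\]

\begin{theorem}[Klein \cite{Klein06}]\label{thm:spanner}
One can find in polynomial time a connected subgraph $H$ with
$T\subseteq H\subseteq G$ such that $\len(H)=O(\len(T))$ and the distance in
$H$ between any $u,v\in V(T)$ is at most $2d(u,v)$.
\end{theorem}

After computing $H$, replace every edge of $G$ by a path of $2\kappa$ unit
edges. We refer to the old vertices and edges as \emph{original}. All lengths,
$\opt$ and $W$ scale by the same factor. The distance guarantee of
Theorem~\ref{thm:spanner} extends to the new vertices of $T$, because
$T\subseteq H$.

Fix a plane embedding of $H$. The length of a face is the length of its
boundary walk. Fix also a breadth-first search tree of $H$, rooted at an
original vertex $r$. The \emph{height} of a vertex is its distance from $r$ in
$H$. Vertices of odd height have degree two, and no two of them are adjacent.
Partition the edges of the tree into paths, called \emph{branches}, by
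continuing the edge into each vertex towards a highest descendant of that
vertex. Each branch ends in its own leaf. The faces and branches have total
length at most $3\len(H)$.

\subsection{Cells and Their Poles}

Choose $\xi\in\{1,\dots,\kappa\}$ uniformly at random. Let $\Delta_0=1$ and
$\Delta_\ell=2^\xi\beta^{\ell-1}$ for $1\le\ell\le\ell^*$, where $\ell^*$ is
the first level with $\Delta_{\ell^*}>2|V|$. Thus
$2\le\Delta_\ell/\Delta_{\ell-1}\le\beta$. Choose a uniformly random odd
integer $\theta\in(0,\Delta_{\ell^*})$.

Let $\ell\ge1$. A \emph{threshold} of level $\ell$ is a positive integer
$a\equiv\theta\pmod{\Delta_\ell}$. A given height is such a threshold with
probability at most $2/\Delta_\ell$. A component of the subgraph of $H$
induced by the heights greater than $a$ is \emph{tall} if it reaches height
$a+\Delta_\ell$. The vertices of height $a$ adjacent to these tall components,
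over all thresholds $a$, are the \emph{cut points} of level $\ell$. Every cut
point of level $\ell+1$ is also one of level $\ell$.

Delete the cut points of level $\ell$ from $H$. Each remaining component
$C^\circ$, together with its incident edges and their endpoints, is a
\emph{cell} $C$ of level $\ell$. The \emph{boundary} of $C$ consists of the
cut points of level $\ell$ in $C$, and also of $r$ if $r\in C$. The cells of
level $0$ are the single edges of $H$, with both endpoints on the boundary.
The cells of each level partition $E(H)$, and each partition refines the next.
So the cells form a tree, whose root is the only cell $H$ of level $\ell^*$.

\begin{lemma}\label{lem:cell}
Let $C$ be a cell of level $\ell\ge1$.
\begin{enumerate}
\item[(a)] From any vertex of $C$, the tree path towards $r$ reaches the
  boundary of $C$ in fewer than $2\Delta_\ell$ steps, without leaving $C$.
\item[(b)] If $r\notin C$ and all boundary vertices of $C$ have the same
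  height, then $C^\circ$ contains the leaf of a branch of length at least
  $\Delta_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The outside neighbors of a tall component are cut points. So $C^\circ$ is
either contained in it or disjoint from it. Let $a$ be the largest threshold
for which $C^\circ$ lies in a tall component, or $0$ if there is none. The
next threshold is at most $a+\Delta_\ell$, so all heights in $C^\circ$ are
less than $a+2\Delta_\ell$. The tree path from a vertex of $C^\circ$ meets the
boundary at height $a$ at the latest. This proves (a).

In (b), this path stops at a cut point and enters it from its only higher
neighbor. That neighbor lies in a tall component, so the cut point has height
exactly $a$. Hence the whole boundary has height $a$, and $C^\circ$ is an
entire tall component. Take a vertex of it of height at least $a+\Delta_\ell$,
and let $y$ be its ancestor of height $a+1$. The branch that enters $y$ has
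the required properties.
\end{proof}

Call a face \emph{$\ell$-short} if its length is less than $\Delta_\ell$.
Partition the cut points of level $\ell$ into \emph{gates} by taking the
transitive closure of the relation ``lie on a common $\ell$-short face''. The
vertices of a gate all have the same height. We count $\{r\}$ as one more
gate. Let $J_\ell$ be the simple bipartite graph that joins each cell of level
$\ell$ to the gates meeting its boundary. It is connected. Let $n_\ell$ be the
number of faces and branches of length at least $\Delta_\ell$. For level $0$,
put $J_0=H$ and let $n_0$ be the number of original edges of $H$.

For a multigraph $J$, let $\rk(J)$ be the dimension of its cycle space over
$\mathbb{F}_2$, and let $\ex(J)=\sum_v\max\{\deg v-2,0\}$. Neither quantity
increases when an edge is deleted or contracted. Both are superadditive over
edge-disjoint subgraphs.

\begin{lemma}\label{lem:count}
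For every level $\ell$, $\rk(J_\ell)\le n_\ell$ and $\ex(J_\ell)\le2n_\ell$.
\end{lemma}

\begin{proof}
This is clear for $\ell=0$. For $\ell\ge1$, map each cut point to its gate and
each other vertex of $H$ to its cell. Every edge of $H$ goes to an edge or a
vertex of $J_\ell$, so we obtain a linear map between the cycle spaces. An
$\ell$-short face is mapped to a single vertex or into the star around one
gate, so its image is zero.

The map is onto. Given a cycle of $J_\ell$, follow it in $H$ by crossing each
of its cells $C$ through $C^\circ$, and by moving within each of its gates
along $\ell$-short faces. The moves within gates map to closed walks in stars
and contribute zero. Since the faces generate the cycle space of $H$,
$\rk(J_\ell)$ is at most the number of faces that are not $\ell$-short.

The two neighbors of a cut point lie in different cells, so $\{r\}$ is the
only gate of degree one. A cell of degree one either contains $r$ or falls
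under Lemma~\ref{lem:cell}(b). So the number of leaves of $J_\ell$ is at most
two plus the number of branches of length at least $\Delta_\ell$. Finally, a
connected graph with at least one edge has $\ex=\#\text{leaves}+2\rk-2$.
\end{proof}

We now choose a set $X\subseteq E(H)$ to buy. For each level $\ell\ge1$, it
contains
\begin{itemize}
\item the boundary of each $\ell$-short face that has a cut point of level
  $\ell$ on it, and
\item for each cell with $g\ge3$ gates, $g-1$ paths in the cell, each of
  length at most $4\Delta_\ell$, that connect its gates.
\end{itemize}
To find these paths, label each vertex of the cell with the gate that it
reaches in Lemma~\ref{lem:cell}(a). An edge between two different labels gives
a path of length at most $4\Delta_\ell$ between those gates. The cell is
connected, so $g-1$ such edges connect all the labels.

\begin{lemma}\label{lem:X}
Let $\Lambda=\sum_{\ell\ge0}\Delta_\ell n_\ell$. Then $\E\Lambda$ and
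$\E\len(X)$ are both $O(\delta^2W)$.
\end{lemma}

\begin{proof}
Each power of two occurs among $\Delta_1,\Delta_2,\dots$ with probability at
most $1/\kappa$. So for every $p>0$,
\begin{equation}\label{eq:geometric}
  \E\sum_{\ell\ge1}\min\{\Delta_\ell,\,p^2/\Delta_\ell\}\le4p/\kappa .
\end{equation}
Sum this over the lengths $p$ of all faces and branches, and note that
$n_0=\len(H)/(2\kappa)$. We get $\E\Lambda=O(\len(H)/\kappa)$. Given $\xi$, an
$\ell$-short face of length $p$ is bought at level $\ell$ with probability at
most $2p/\Delta_\ell$. By \eqref{eq:geometric}, the faces cost
$O(\len(H)/\kappa)$ in expectation. The paths bought at level $\ell$ cost at
most $8\Delta_\ell\ex(J_\ell)\le16\Delta_\ell n_\ell$. The lemma follows since
$\len(H)=O(W)$.
\end{proof}

Let $\hat G=G/X$ and $\hat H=H/X$, with loops deleted, and let $\hat C$ be the
image of a cell $C$. The images of the boundary vertices of $C$ are its
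\emph{poles}. Every gate becomes a single vertex, and so do all the gates of a
cell with three or more of them. Hence \emph{every cell has one or two poles}.
If $C$ has level $\ell$, then inside $\hat C$ every vertex is within
$2\Delta_\ell$ of a pole. By the labeling argument above, the poles are within
$4\Delta_\ell$ of each other. A vertex of $\hat C$ that is not a pole is a
component of $X$ contained in $C^\circ$. So all its edges in $\hat H$ belong
to $\hat C$, and it can be a pole only of proper descendants of $C$.

For a cell $P$ of positive level, define a multigraph $\Gamma_P$. Its vertices
are the poles of the children of $P$; these include the poles of $P$. Each
child with two poles is an edge between them.

\begin{lemma}\label{lem:gamma}
Each $\Gamma_P$ is connected and has diameter $O(\beta)$. The sum of
$\ex(\Gamma_P)+\rk(\Gamma_P)$ over the cells $P$ of level $\ell$ is at most
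$3n_{\ell-1}$.
\end{lemma}

\begin{proof}
The graph $\hat P$ is connected and the images of its children meet only in
poles, so $\Gamma_P$ is connected. Start at a boundary vertex of a child and
follow the path given by Lemma~\ref{lem:cell}(a) for $P$. Heights decrease
along it, so it meets $O(\beta)$ boundary vertices of level $\ell-1$.
Consecutive ones lie in a common child. Thus every vertex of $\Gamma_P$ is
within $O(\beta)$ edges of one of the at most two poles of $P$, which bounds
the diameter.

The graphs $\Gamma_P$ of level $\ell$ are edge-disjoint. By
Lemma~\ref{lem:count} it suffices to show that their union is a minor of
$J_{\ell-1}$. For $\ell=1$ the union is $\hat H$. For $\ell>1$, contract in
$J_{\ell-1}$ all edges at each cell with one pole, and one edge at each cell
with two poles. This merges only gates that have the same image in $\hat H$.
Conversely, two gates with the same image are joined by a path in $X$. Cut
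this path at the boundary vertices of level $\ell-1$. A piece that joins two
different gates lies in a cell with one pole, so those gates are merged. The
contraction therefore produces exactly the union.
\end{proof}

\subsection{Embedding the Graph}

For each cell $P$ of level $\ell\ge1$, let $G_P$ be a new copy of the subgraph
of $\hat G$ induced by the vertices within distance $2\Delta_\ell$ of
$\hat P$. It is planar and has diameter at most $12\Delta_\ell$. Join each
vertex of $\Gamma_P$, as a vertex of $\hat H$, to its copy in $G_P$ by a new
path of length $\Delta_{\ell-1}/\delta$. These paths are the \emph{tolls} of
$P$. Let $U_P$ be the union of $G_P$ and its tolls. It has diameter at most
$2\Delta_\ell/\delta$.

For a cell $C$, let $N_C$ be the union of $\hat C$ and all $U_P$ for which $P$
is $C$ or a descendant of $C$. Let $N$ be the network of the root cell; it has
polynomial size. The vertices of $N_C$ other than the poles of $C$ are
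\emph{inner} to $C$. Every edge of $N$ at such a vertex belongs to $N_C$.

There is a natural projection from $N$ to $\hat G$, which sends copies to
their originals and collapses the tolls. So a solution in $N$ gives a solution
in $G$ at an extra cost of at most $\len(X)$. The next lemma goes in the other
direction. Write $h(v)=d(v,T)$.

\begin{lemma}\label{lem:embed}
In polynomial time one can sample, for each $v\in V$, a vertex $v^*$ of
$\hat H$ or of some $G_P$ that projects to the image of $v$, such that:
\begin{enumerate}
\item[(a)] if $v^*\in G_P$ and $P$ has level $\ell$, then
  $\Delta_\ell\le2\beta\,h(v)$;
\item[(b)] the optimum $\opt_N$ for the pairs $s_i^*t_i^*$ in $N$ satisfies
  $\E\,\opt_N\le(1+O(\delta))\opt$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a random retraction $\pi$ onto $T$, in the manner of
\cite{CKR,LN}. For each $j\ge0$ one can sample a partition of $V$ into sets of
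diameter at most $2^j$ in the metric $d$, which separates the ends of any
given edge with probability $O(2^{-j})$ \cite{KPR}. Choose also a uniformly
random $\zeta\in(1/2,1]$. These choices are independent of $\xi$ and $\theta$.

For $v\in T$, let $\pi(v)=v$ and let $v^*$ be its image in $\hat H$. For
$v\notin T$, define $j=j(v)\ge0$ by $\zeta2^j\le h(v)<\zeta2^{j+1}$, so that
$2^{j-1}<h(v)<2^{j+1}$. Let $\pi(v)$ be the vertex of $T$ nearest to the set
containing $v$ in partition $j$. Let $\ell=\ell(v)$ be the least level with
$\Delta_\ell>2^j$, and let $P$ be a cell of level $\ell$ containing $\pi(v)$.
Break ties by a fixed order. We have
\[
  d(v,\pi(v))\le2^j+h(v)\le\min\{3h(v),\,2\Delta_\ell\}.
\]
So $G_P$ contains a copy of $v$, which we take as $v^*$. Part (a) holds
because $\Delta_{\ell-1}\le2^j<2h(v)$.

From $v^*$ we can walk in $G_P$ to the copy of $\pi(v)$, and on to the copy of
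a pole of a child containing $\pi(v)$. We then take the toll and walk in
$\hat H$ to $\pi(v)$. This walk has length $O(h(v)/\delta)$. Now let $uv$ be
an edge outside $T$, with $h=h(v)\ge h(u)$. Because of the subdivision,
$h\ge1$. By Theorem~\ref{thm:spanner}, $H$ has a path $R$ of length $O(h)$
from $\pi(u)$ to $\pi(v)$. Hence $u^*$ and $v^*$ are always within distance
$O(h/\delta)$ in $N$.

Suppose that $u\notin T$. We claim that $u^*$ and $v^*$ lie in different
copies with probability $O(1/(h\kappa))$. For this to happen, either
$j(u)\ne j(v)$, or $j(u)=j(v)$ and that partition separates $u$ from $v$. This
has probability $O(1/h)$. Condition on such a choice of $\zeta$ and the
partitions. If the levels of $u$ and $v$ differ, then $j(v)=j(u)+1$ and
$2^{j(v)}$ is one of the $\Delta_\ell$. This has probability at most
$1/\kappa$. If the levels agree and the cells differ, then $R$ contains a cut
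point of level $\ell(v)$. Given $\xi$, this has probability
$O(h/\Delta_{\ell(v)})$. The ratio $\Delta_{\ell(v)}/2^{j(v)}$ is uniform on
$\{2,4,\dots,2^\kappa\}$, so the average over $\xi$ is $O(1/\kappa)$. This
proves the claim.

If $u^*$ and $v^*$ lie in the same copy, or if $uv$ is an edge of $T$, their
distance is at most $1$. So an edge with both ends outside $T$ has expected
stretch $1+O(1/(\delta\kappa))=1+O(\delta)$. Of the $2\kappa$ edges that
replace an original edge, at most two have exactly one end in $T$, and these
have stretch $O(1/\delta)$. Hence each original edge is mapped to a walk of
expected length at most $(1+O(\delta))\,2\kappa$. Some optimal solution buys
and rents only whole original edges. Replacing them by their walks proves (b).
\end{proof}

\section{Rent-or-Buy in Nested Networks}
\label{sec:dp}

We now fix all random choices. For $F\subseteq E(N)$ and a cell $C$ with two
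poles, let $x_C$ be the least rent of a path in $N_C$ between the poles. If
$C$ has level $\ell$, then $x_C\le4\Delta_\ell$. For a cell with one pole put
$x_C=0$.

\subsection{Cutting the Pairs at Poles}

A \emph{job} of a cell $P$ is a weighted pair of vertices of $N_P$ that must
be routed inside $N_P$. Initially the pairs $s_i^*t_i^*$ are jobs of the root
cell. We will cut jobs until no end of a job of $P$ is inner to a child of
$P$.

Partition the edges of $\Gamma_P$ into \emph{chains}. These are the maximal
paths, possibly closed, whose internal vertices have degree two in $\Gamma_P$.
If $\Gamma_P$ is a cycle, it is one closed chain starting at an arbitrary
vertex. Orient each chain from left to right. An end $v$ of a job of $P$ has a
\emph{position} in $\Gamma_P$, defined as follows. If $v\in V(\Gamma_P)$, the
position is $v$. If $v$ is inner to a child with one pole, it is that pole. If
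$v$ is inner to a child with two poles, it is that edge. An end in $G_P$ has
no position.

We process the levels from the top down. A job $uv$ of $P$ is treated by the
following two rules.
\begin{enumerate}
\item If $u$ and $v$ are inner to the same child $C$, it becomes a job of $C$.
\item Otherwise, suppose that $u$ is inner to a child $C$. If $C$ has one
  pole, that is the \emph{predicted pole} of $u$. If $C$ has two poles, the
  predicted pole is the right one when the position of $v$ occurs to the right
  of $C$ on its chain, and the left one in all other cases. Define the
  predicted pole of $v$ in the same way. Replace each inner end by its
  predicted pole. Between that end and that pole, create a job of the
  corresponding child with the same weight.
\end{enumerate}
Cells of level $0$ have no inner vertices and so receive no jobs. Each pair
gives at most two jobs per level. When the process ends, the jobs of $P$ have
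their ends in $V(\Gamma_P)\cup V(G_P)$. Let $\val(F)$ be $\len(F)$ plus the
sum, over all final jobs, of the weight times the least rent in the network of
the job's cell. The jobs that come from a pair connect its terminals, so the
cost of $F$ in $N$ is at most $\val(F)$.

\begin{lemma}\label{lem:cut}
$\min_F\val(F)\le(1+O(\delta))\opt_N+O(\Lambda)$.
\end{lemma}

\begin{proof}
We start from an optimal solution and maintain a set $F$ and a route for every
job. Consider the moment when a cell $P$ of level $\ell$ is processed.

First give the jobs of $P$ simple routes of least rent. A route \emph{crosses}
a child $C$ if it contains a path in $N_C$ between the two poles. If a child
with $x_C>0$ is crossed by routes of $P$ of total weight at least $1$, buy a
path of rent $x_C$ between its poles and recompute these routes. This does not
increase the cost. After repeating it as often as possible, we have:
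\begin{quote}
($*$) Each child with $x_C>0$ is crossed by routes of $P$ of total weight less
than $1$.
\end{quote}
Let $\Theta_P$ be the amount now spent on the tolls of $P$, by $F$ and by the
jobs of $P$. If these jobs send weight $y$ through a toll, that toll
contributes at least $\min\{y,1\}\Delta_{\ell-1}/\delta$ to $\Theta_P$.

Let $u$ be an end that is inner to a child $C$ with two poles. Consider the
longest initial segment of the route from $u$ that lies in $N_C$. Under rule
1, call $u$ \emph{stray} if this segment is not the whole route. Under rule 2,
call $u$ stray if the segment misses the predicted pole. Ends that are not
stray, and ends inner to a child with one pole, need no change in the route.
For a stray end under rule 1, replace the part of the route between the two
poles by a path in $N_C$. Under rule 2, insert at the end of the segment a
trip in $N_C$ to the predicted pole and back. Either change adds at most
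$2x_C$ to the rent. Let $D_C$ be the total weight of the stray ends in $C$. If
$D_C>1$, we buy the path instead of renting it. The cost thus grows by at most
\begin{equation}\label{eq:repair}
  8\Delta_{\ell-1}\sum_{C:\,x_C>0}\min\{D_C,1\}.
\end{equation}

To bound the sum, follow the unmodified route from a stray end. It leaves
$N_C$ to the left or to the right. By the choice of the predicted pole, the
position of the other end does not occur on the chain in that direction,
except possibly at the end vertex of a closed chain. The route is simple, so
it crosses the children of the chain one after another until it enters a toll
or reaches the end of the chain. If $\Gamma_P$ is a path, then the chain ends
in a vertex of degree one, and the route must enter a toll there at the
latest.

Sort the stray ends into classes by chain, direction and place of exit. The
exit is a toll, or, when $\Gamma_P$ is not a path and the route gets that far,
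the end of the chain. Consider a class of weight $y$, and let $C^*$ be the
last child with $x_{C^*}>0$ before the exit. The ends of the class in $C^*$
contribute at most $\min\{y,1\}$ to the sum in \eqref{eq:repair}. The routes
from its ends in earlier children all cross $C^*$. By ($*$), these ends
together contribute at most $\min\{y,1\}$ as well.

Each toll is the exit of at most two classes. Each chain has at most two
classes that exit at its ends. If $\Gamma_P$ is not a path, then it is a cycle
or each of its chains ends in a vertex of degree at least three. So it has at
most $3\ex(\Gamma_P)+\rk(\Gamma_P)$ chains. Hence \eqref{eq:repair} is at most
\[
  32\delta\,\Theta_P+O(\Delta_{\ell-1})\bigl(\ex(\Gamma_P)+\rk(\Gamma_P)\bigr).
\]

The spending counted in $\Theta_P$ never changes afterwards, and different
cells have disjoint tolls. So $\sum_P\Theta_P$ is at most the final cost $Z$.
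By Lemma~\ref{lem:gamma}, $Z\le\opt_N+32\delta Z+O(\Lambda)$, and the lemma
follows.
\end{proof}

\subsection{Breaking Up Large Cells}

Let $m_P$ be the total weight of the ends of jobs of $P$ that lie in $G_P$.
These ends are terminals $s_i^*$ or $t_i^*$, and each terminal of each pair is
counted at most once. Writing $\ell(P)$ for the level of $P$,
Lemma~\ref{lem:embed}(a) gives
\begin{equation}\label{eq:mass}
  \sum_P m_P\,\Delta_{\ell(P)}\le2\beta W .
\end{equation}
Put $\mu_P=2|E(\Gamma_P)|+m_P$ and $B=\beta^3/\delta^2$. The cell $P$ is
\emph{large} if $\mu_P>B$, and \emph{small} otherwise. We spread $\mu_P$ over
$G_P$ as vertex masses. The copy of a vertex of $\Gamma_P$ receives its degree
in $\Gamma_P$, and every vertex receives the weight of the job ends located at
it.

\begin{lemma}\label{lem:hub}
For each large $P$ one can find a connected subgraph $S_P\subseteq U_P$ that
contains the poles of $P$ and has the following properties.
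\begin{enumerate}
\item[(a)] A toll is contained in $S_P$ or disjoint from it.
\item[(b)] Each component of $U_P-V(S_P)$ has mass at most $B$.
\item[(c)] No child has poles in two different components of $U_P-V(S_P)$.
\end{enumerate}
Moreover, $\sum_P\len(S_P)=O(\delta)(\Lambda+W)$.
\end{lemma}

\begin{proof}
Let $P$ have level $\ell$. For each child $C$ with two poles, take a path
$\sigma_C$ of length at most $4\Delta_{\ell-1}$ between its poles, in the copy
of $\hat C$ inside $G_P$. These paths form a subdivision $\Sigma$ of
$\Gamma_P$. Extend a breadth-first search tree of $\Gamma_P$ to a spanning
tree of $\Sigma$. Then attach the other vertices of $G_P$ along shortest paths
to $\Sigma$. In the resulting rooted tree, a path to the root has at most
$12\Delta_\ell$ edges outside $\Sigma$. By Lemma~\ref{lem:gamma}, the rest of
it lies in $O(\beta)$ of the paths $\sigma_C$.

In a planar graph with a rooted spanning tree and nonnegative vertex masses,
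one can find two paths to the root whose removal leaves at most $2/3$ of the
mass in each component \cite{LT}. As long as a component of mass greater than
$B$ remains, apply this to $G_P$ with the masses restricted to that component,
and remove the two paths. For each $j\ge0$, the components treated with mass
in $(B(3/2)^j,B(3/2)^{j+1}]$ are disjoint. So at most $6\mu_P/B$ paths are
removed.

Let $S_P$ consist of these paths, the paths to the root from the copies of the
poles of $P$, and every $\sigma_C$ whose interior they meet. Then add every
toll that ends in this subgraph. Properties (a) and (b) are immediate. If
neither pole of $C$ is in $S_P$, then $\sigma_C$ and the two tolls avoid
$S_P$, which gives (c). Also
$\len(S_P)=O(\mu_P/B)\cdot\beta\Delta_\ell/\delta$.

By the diameter bound, every chain has $O(\beta)$ edges, so
$|E(\Gamma_P)|=O(\beta)(1+\ex(\Gamma_P))$. Since $\mu_P>B$, it follows that
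$\mu_P=O(\beta\ex(\Gamma_P)+m_P)$. By Lemma~\ref{lem:gamma} and
\eqref{eq:mass}, the sum of $\mu_P\Delta_{\ell(P)}$ over the large cells is
$O(\beta^2)(\Lambda+W)$. The choice of $B$ finishes the proof.
\end{proof}

We will buy every $S_P$. The remaining decisions then fall into \emph{units}.
A unit consists of a connected graph $U$, a set of vertices called
\emph{sites}, some \emph{virtual edges} between sites, and some jobs. A
virtual edge stands for a child $C$ with two poles. It has length $x_C$ and
cannot be bought.

A small cell $P$ has one unit. Its graph is $U_P$, its sites and virtual edges
are the vertices and edges of $\Gamma_P$, and its jobs are those of $P$. For a
large cell, contract $S_P$ to a vertex $z$. Each component of $U_P-V(S_P)$
forms a unit together with $z$. Its sites are $z$ and its vertices of
$\Gamma_P$, and its virtual edges are the edges of $\Gamma_P$ with an end in
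the component. By Lemma~\ref{lem:hub}(c), the vertex $z$ separates the units
from each other. So a job with ends in different units can be cut at $z$
without changing its cost.

In both cases a unit has at most $B+1$ sites and at most $B$ virtual edges.
Its job ends outside the sites have total weight at most $B$. Its graph has
diameter at most $4\Delta_{\ell(P)}/\delta$. Fix a shortest path in $U$ between
every two vertices, and call these paths \emph{canonical}.

\begin{lemma}\label{lem:few}
Consider a unit with fixed lengths on its virtual edges. Let its graph have
diameter at most $D$, and let its job ends outside the sites have total weight
$m\le B$. For each $\gamma\in(0,1/2]$ there is a union of at most
$q=(B/\gamma)^{O(1)}$ canonical paths whose cost exceeds the optimum of the
unit by at most $8\gamma Dm$.
\end{lemma}

\begin{proof}
Let $F$ be optimal. One possible solution buys a tree on the sites and rents a
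path from every other job end to a site. So $\len(F)\le2BD$. If $\gamma D<1$,
then $F$ has at most $2B/\gamma$ edges and we are done. Otherwise let
$\rho=\lfloor\gamma D\rfloor$. Call a vertex \emph{crowded} if the ball of
radius $\rho$ around it in $U$ contains at least $\gamma\rho$ edges of $F$.
Let $Y$ be a maximal set of crowded vertices at pairwise distance greater than
$2\rho$. Their balls are disjoint, so $|Y|\le4B/\gamma^2$. Let $Y'$ consist of
$Y$ and the sites.

From a job end that is not a site, follow a simple route of least rent until
it reaches a site or a crowded vertex, or until it ends. This prefix uses no
virtual edge. Let $p$ be its length. Cutting it into pieces of $\rho$ edges
shows that it has at most $\gamma(p+\rho)$ edges of $F$. Its rent is at most
$D$, so $p\le3D$. Renting the whole prefix therefore adds at most $4\gamma D$.
If it stops at a crowded vertex, we also rent a trip from there to $Y$ and
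back, which adds at most $4\rho$. Thus, at a total extra cost of at most
$8\gamma Dm$, each route consists of fully rented parts and at most one part
between two vertices of $Y'$.

Route the latter parts on paths of least rent. Break ties consistently, so
that any two of the paths meet in at most one subpath; as in distance
preservers \cite{CE}, this limits their branching. Cut the paths at $Y'$ and
at the ends of all these common subpaths. We obtain $O(|Y'|^6)$ pieces, any
two of which are equal or edge-disjoint. Each piece is a virtual edge or a
path in $U$. A piece in $U$ that carries weight $y$ costs at least
$\min\{y,1\}$ times its length. Replace it by the canonical path between its
ends, which we buy if $y\ge1$ and rent otherwise. Buy nothing else. The cost
does not increase.
\end{proof}

\subsection{A Dynamic Program}

Set $\gamma=\delta^2/\beta$, and let $q$ be as in Lemma~\ref{lem:few}. Call
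$F\subseteq E(N)$ \emph{structured} if it is the union of all the $S_P$, of at
most $q$ canonical paths in each unit, and of an arbitrary subset of
$E(\hat H)$.

\begin{lemma}\label{lem:structured}
Some structured $F$ has $\val(F)\le\min_{F'}\val(F')+O(\delta)(\Lambda+W)$.
\end{lemma}

\begin{proof}
Take a minimizer and add the subgraphs $S_P$; Lemma~\ref{lem:hub} bounds their
cost. Discard any other edges of $U_P$ with both ends in $S_P$. Then treat the
units one at a time, with the current values $x_C$ as the lengths of the
virtual edges.

A change in a unit of $P$ affects the jobs of that unit. It affects other jobs
only through $x_P$, and only if they belong to proper ancestors of $P$. If $P$
is large or has one pole, then $x_P$ stays $0$. Otherwise, fix simple routes
of least rent for the jobs of the proper ancestors. Add to the unit one job
between the poles of $P$, whose weight is the total weight of these routes
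that cross $P$. Its ends are sites, so $m$ is unchanged. Now replace the part
of $F$ in the unit by the solution from Lemma~\ref{lem:few}. This increases
$\val(F)$ by at most $8\gamma Dm$. By \eqref{eq:mass}, the total increase is
at most $(32\gamma/\delta)\sum_Pm_P\Delta_{\ell(P)}\le64\delta W$.
\end{proof}

For a cell $C$ and an integer $0\le x\le4\Delta_{\ell(C)}$, consider the
structured sets $F$ with $x_C=x$. Let $f(C,x)$ be the minimum, over these
sets, of $\len(F\cap N_C)$ plus the cost of the jobs of $C$ and its
descendants. If there is no such set, let $f(C,x)=\infty$. The networks of the
children of $P$ are edge-disjoint and are attached only at their poles. So
their interiors influence the rest of $N_P$ only through the numbers $x_C$.
This gives the following recurrences.

\medskip\noindent\textbf{The cell has level $0$.}
If $C$ has two poles, then $f(C,0)=1$ and $f(C,1)=0$. If it has one pole, then
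$f(C,0)=0$.

\medskip\noindent\textbf{The cell is small.}
Enumerate all unions $F_U$ of at most $q$ canonical paths in the unit of $P$,
and all values $x_C$ for its at most $B$ virtual edges. These determine the
least rent $d'(u,v)$ between any two vertices of the unit, and hence $x_P$.
Then $f(P,x)$ is the minimum of
\begin{equation}\label{eq:dp}
  \len(F_U)+\sum_{C\text{ child of }P}f(C,x_C)
  +\sum_{\text{jobs }uv\text{ of }P}w_{uv}\,d'(u,v)
\end{equation}
over the choices with $x_P=x$, where $w_{uv}$ is the weight of the job.

\medskip\noindent\textbf{The cell is large.}
Here $x_P=0$. Minimize \eqref{eq:dp} separately for each unit, using only its
own jobs and the children that are its virtual edges. Then $f(P,0)$ is the sum
of these minima, of $\len(S_P)$, and of $\min_xf(C,x)$ over the remaining
children $C$.

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
The recurrences find a structured $F$ of minimum $\val(F)$. They enumerate
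$|V(N)|^{O(q+B)}$ choices, and $q+B=2^{O(1/\delta^2)}$. We output $X$ together
with the projection of $F$. The routes in $N$ project to routes in $G$, so
this solution costs at most $\val(F)+\len(X)$. By Lemmas~\ref{lem:cut}
and~\ref{lem:structured}, that is at most
\[
  (1+O(\delta))\opt_N+O(\Lambda)+O(\delta)W+\len(X).
\]
By Lemmas~\ref{lem:X} and~\ref{lem:embed}(b), and since $\opt\le W$, the
expectation is at most $\opt+O(\delta)W$. The subdivision is undone at no cost
as in Appendix~\ref{app:unit}. Dividing $\delta$ by a constant completes the
proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AA} B.~Awerbuch and Y.~Azar. Buy-at-bulk network design.
\emph{FOCS}, 1997.

\bibitem{BHM} M.~Bateni, M.~Hajiaghayi, and D.~Marx. Approximation schemes for
Steiner forest on planar graphs and graphs of bounded treewidth.
\emph{J.~ACM}, 58(5), 2011. arXiv:0911.5143.

\bibitem{BHM-pc} M.~Bateni, M.~Hajiaghayi, and D.~Marx. Prize-collecting
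network design on planar graphs. arXiv:1006.4339, 2010.

\bibitem{BKLP} L.~Becchetti, J.~K\"onemann, S.~Leonardi, and M.~P\'al. Sharing
the cost more efficiently: improved approximation for multicommodity
rent-or-buy. \emph{ACM Trans.\ Algorithms}, 3(2), 2007.

\bibitem{BKM} G.~Borradaile, P.~Klein, and C.~Mathieu. An $O(n\log n)$
approximation scheme for Steiner tree in planar graphs. \emph{ACM Trans.\
Algorithms}, 5(3), 2009.

\bibitem{CKR} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation
algorithms for the 0-extension problem. \emph{SODA}, 2001.

\bibitem{CEK} C.~Chekuri, A.~Ene, and N.~Korula. Prize-collecting Steiner tree
and forest in planar graphs. arXiv preprint, June 2010.

\bibitem{CJ} C.~Chekuri and R.~Jain. Length-constrained network design in
planar digraphs. arXiv:2607.25811, 2026.

\bibitem{CLPP} V.~Cohen-Addad, H.~Le, M.~Pilipczuk, and M.~Pilipczuk. Planar
and minor-free metrics embed into metrics of polylogarithmic treewidth with
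expected multiplicative distortion arbitrarily close to 1. \emph{FOCS}, 2023.

\bibitem{CE} D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise
distance preservers. \emph{SIAM J.\ Discrete Math.}, 20(2), 2006.

\bibitem{EGRS} F.~Eisenbrand, F.~Grandoni, T.~Rothvo\ss, and G.~Sch\"afer.
Connected facility location via random facility sampling and core detouring.
\emph{J.\ Comput.\ Syst.\ Sci.}, 76(8), 2010.

\bibitem{FKLS} L.~Fleischer, J.~K\"onemann, S.~Leonardi, and G.~Sch\"afer.
Simple cost sharing schemes for multicommodity rent-or-buy and stochastic
Steiner tree. \emph{STOC}, 2006.

\bibitem{GJ} M.~Garey and D.~Johnson. The rectilinear Steiner tree problem is
NP-complete. \emph{SIAM J.\ Appl.\ Math.}, 32(4), 1977.

\bibitem{GW} M.~Goemans and D.~Williamson. A general approximation technique
for constrained forest problems. \emph{SIAM J.\ Comput.}, 24(2), 1995.

\bibitem{GKPR} A.~Gupta, A.~Kumar, M.~P\'al, and T.~Roughgarden. Approximation
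via cost sharing: simpler and better approximation algorithms for network
design. \emph{J.~ACM}, 54(3), 2007.

\bibitem{Klein06} P.~Klein. A subset spanner for planar graphs, with
application to subset TSP. \emph{STOC}, 2006.

\bibitem{Klein08} P.~Klein. A linear-time approximation scheme for TSP in
undirected planar graphs with edge-weights. \emph{SIAM J.\ Comput.}, 37(6),
2008.

\bibitem{KPR} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network
decomposition, and multicommodity flow. \emph{STOC}, 1993.

\bibitem{KGR} A.~Kumar, A.~Gupta, and T.~Roughgarden. A constant-factor
approximation algorithm for the multicommodity rent-or-buy problem.
\emph{FOCS}, 2002.

\bibitem{Le} H.~Le. Planar graphs embed into graphs with treewidth
$O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem{LN} J.~R.~Lee and A.~Naor. Extending Lipschitz functions via random
metric partitions. \emph{Invent.\ Math.}, 160(1), 2005.

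\bibitem{LT} R.~Lipton and R.~Tarjan. A separator theorem for planar graphs.
\emph{SIAM J.\ Appl.\ Math.}, 36(2), 1979.

\end{thebibliography}

\appendix

\section{Reducing to Unit Edge Lengths}
\label{app:unit}

Suppose that every pair is given a simple path, and let $y_e$ be the total
weight of the paths through $e$. For these routes it is best to buy exactly
the edges with $y_e\ge1$, at a total cost of $\sum_ec(e)\min\{y_e,1\}$. This
expression does not change when the weights are capped at $1$. It also does
not change when edges are subdivided, because a simple path between terminals
uses all of a subdivided edge or none of it. So both operations preserve the
optimum, and solutions transfer back through their routes.

Assume then that $w_i\le1$ for all $i$. Set aside the pairs with
$w_i\le\eps/k$ and rent shortest paths for them. For an optimal $F$ we have
$d(s_i,t_i)\le d_F(s_i,t_i)+\len(F)$, so this loses at most $\eps\,\opt$.

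Let $\opt'$ be the optimum for the remaining pairs, and let $L$ be the largest
value of $w_i\,d(s_i,t_i)$ among them. Then $L\le\opt'\le kL$. If no pair
remains or $L=0$, nothing needs to be bought. Otherwise, no optimal route uses
an edge longer than $k^2L/\eps$. Delete those edges and treat the connected
components separately. Round each remaining length up to a positive multiple
of $\eps L/|E|$. This increases the optimum by at most $\eps L\le\eps\,\opt$.
Finally, subdivide every edge into pieces of length $\eps L/|E|$ and rescale.
The resulting graph has unit edge lengths and size polynomial in $|E|$, $k$
and $1/\eps$, and it is planar if $G$ is.

\end{document}
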